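# Finite time pinch-off for the Mullins–Sekerka flow in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Mullins–Sekerka flow is the sharp interface model of coarsening by bulk diffusion. Experiments and computations indicate that thin necks break under this flow, but to our knowledge no such singularity has been constructed. For every integer $j\ge2$ we construct an embedded torus in $\mathbb R^3$ whose hole closes at a single point at a finite time $T$. The neck has radius asymptotic to $\big(\frac{18j}{2j-3}\frac{T-t}{|\log(T-t)|}\big)^{1/3}$ and length $(T-t)^{1/(2j)+o(1)}$. The main idea is to use a flat profile that breaks the scaling of the flow, so that the neck becomes slender and obeys a reduced equation. The neglected terms carry a capillary instability that is faster than the collapse. We control it by an energy estimate with a shrinking radius of analyticity.

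## 1. Introduction

When a mixture separates into two phases, matter diffuses through the bulk in a way that lowers the area of the interface. The standard description of this process is the Mullins–Sekerka flow [16] of a closed surface $\Gamma_t$ in a container $B\subset\mathbb R^3$:

$$
\begin{cases}
\Delta\mu=0 & \text{in } B\setminus\Gamma_t,\\
\mu=H,\quad V=\partial_n\mu^+-\partial_n\mu^- & \text{on }\Gamma_t,\\
\partial_n\mu=0 & \text{on }\partial B .
\end{cases}
\tag{MS}
$$

Here $\mu$ is the chemical potential, $n$ is the unit normal pointing to the side marked $+$, $H=\operatorname{div}_\Gamma n$, and $V$ is the normal velocity. The flow does not depend on the choice of $n$. It preserves the enclosed volume and decreases the area. Away from the container wall it is invariant under

$$
\Gamma_t\longmapsto a\,\Gamma_{t/a^3},\qquad a>0. \tag{1.1}
$$

### 1.1. Background

**1.1.1. Smooth and weak solutions.** The flow (MS) is the sharp interface limit of the Cahn–Hilliard equation [3, 18]. Local well-posedness is due to Chen, Hong and Yi [7] and to Escher and Simonett [9]. Solutions are global near spheres [10] and near strictly stable periodic equilibria [2]. There is no comparison principle, and convexity can be lost [15]. The weak solution theories [12, 14, 19] allow for changes of topology.

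**1.1.2. Pinch-off.** A component of a disconnected interface can shrink and vanish, as happens for concentric spheres. The breaking of a neck in a connected interface is much less understood. Nichols and Mullins [17] showed that a cylinder is linearly unstable. Aagesen et al. [1] observed the breakup of rods by X-ray tomography. They described it by a numerically computed conical self-similar solution, whose radius and length are both of order $(T-t)^{1/3}$. We know of no proof that a smooth solution of (MS) develops a neck singularity.

The closest rigorous result is due to Wheeler [20] and concerns surface diffusion, the local fourth order analogue of (MS). He constructs a self-similar neck that closes the hole of a torus or separates a dumbbell. We also use a torus, but our equation is non-local and our mechanism is different. See [8] for a survey of pinching singularities.

### 1.2. Main result

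Let $B$ be the ball of radius $10$ centered at the origin, and let $(r,\theta,z)$ be cylindrical coordinates.

**Theorem 1.1 (Existence of finite time pinch-off).** *For every integer $j\ge2$ there is a real analytic embedded torus of revolution $\Gamma_0\subset B$ whose smooth solution of (MS) has a finite maximal time $T$. Near the origin, $\Gamma_t$ is a graph $r=R(t,z)$, and the following hold as $t\to T$.*

- *(Rate.) The distance $R_{\min}(t)$ from $\Gamma_t$ to the axis satisfies*
$$
R_{\min}(t)^3=\Big(\frac{18j}{2j-3}+o(1)\Big)\frac{T-t}{|\log(T-t)|}. \tag{1.2}
$$
*The mean curvature at the waist has size $(1+o(1))/R_{\min}(t)$.*

- *(Profile.) There is a function $\ell(t)=(T-t)^{\frac1{2j}+o(1)}$ such that*
$$
\frac{R(t,\ell(t)\eta)}{R_{\min}(t)}\longrightarrow(1+\eta^{2j})^{1/3}\quad\text{in }C^\infty_{\rm loc}(\mathbb R). \tag{1.3}
$$

- *(Single singular point.) Away from the origin, $\Gamma_t$ converges smoothly to an embedded surface. The limit has a cusp: $R(T,z)=|z|^{\frac{2j}3+o(1)}$ as $z\to0$.*

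*Comments on Theorem 1.1.*

*1. A new mechanism.* The curvature exceeds the self-similar rate $(T-t)^{-1/3}$ by a logarithmic factor, and the final shape is a cusp. These singularities therefore differ from the cones in [1].

*2. The initial data.* The torus $\Gamma_0$ belongs to the explicit family (5.10), in which $j-1$ parameters are selected by a topological argument. No numerical computation is used.

*3. Scope.* We do not claim that these solutions are stable. We also do not construct the conical solution of [1], or treat surfaces of genus zero.

### 1.3. Proof strategy

**1.3.1. A flat profile and a reduced equation.** We take the main idea from the work of Liu, Wang and Zhou [13] on the Keller–Segel equation with logistic damping. They choose a profile that is flat to high order at the origin. This changes the blowup scale and makes the highest order term subcritical. They then treat finitely many Taylor coefficients by modulation and Brouwer's theorem, and obtain damping for the rest from the dilation. Flat profiles appeared earlier for the nonlinear heat equation [5] and for mean curvature flow [4]. For (MS), flatness makes the neck slender, and the flow reduces to an ordinary differential equation in each cross-section.

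**1.3.2. Damping at all orders.** The neck collapses more slowly, by a logarithm, than ripples grow on it. The damping gained from a fixed number of derivatives cannot offset this, so we estimate all derivatives together. This uses a time dependent radius of analyticity, as in [11], which also varies in space, as in [6]. We commute these derivatives with the non-local operator through a change of variables in the Dirichlet integral.

### 1.4. Structure of the paper

Section 2 describes the mechanism in a formal model. Section 3 sets up the geometry. Section 4 treats the linear elliptic problem for $\mu$ and justifies the reduced equation. Section 5 contains the nonlinear analysis and the proof of Theorem 1.1.

### 1.5. Notations

We identify $\mathbb T=\mathbb R/2\pi\mathbb Z$ with $[-\pi,\pi]$ and put $d(x)=2\sin(x/2)$. A prime denotes $\partial_x$, a dot denotes $d/dt$, and $\|\cdot\|$ is the norm of $L^2(\mathbb T)$. We write $f\simeq g$ if $c\le f/g\le C$. The integer $j\ge2$ is fixed, and all constants may depend on it.

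## 2. Motivating example of a slender neck

This section is formal and is not used in the proofs.

Consider a tube $r=h(t,z)$ with waist radius $\lambda$ that varies on a length $\ell\gg\lambda$. The potential equals about $1/h$ on the tube and decays logarithmically out to distance $\ell$. With $L=\log(\ell/\lambda)$, this gives $hh_t\approx-1/(Lh)$, that is,

$$
\partial_t(h^3)=-3/L. \tag{2.1}
$$

This equation has the solutions $h^3=\lambda^3+z^{2j}$, for which $\ell^{2j}=\lambda^3$. The aspect ratio $\lambda/\ell=\ell^{2j/3-1}$ tends to zero exactly when $j\ge2$. So a generic quadratic minimum leaves the slender regime, whereas a flat minimum stays in it.

In the variables $\eta=z/\ell$ and $\tau=-\log\ell$, a perturbation $\eta^m$ of $h^3/\lambda^3$ evolves like $e^{(2j-m)\tau}$. The modes $m=0$ and $m=2j$ correspond to changing $\lambda$ and $\ell$. There remain $j-1$ even unstable modes, and all higher modes are damped.

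The model omits short waves. On a cylinder of radius $\lambda$, a ripple of wave number $k/\lambda$ grows at the rate $\lambda^{-3}(1-k^2)/(I_0(k)K_0(k))$, where $I_0,K_0$ are the modified Bessel functions. For $k$ near $1/2$, this rate is of order $L$ in the time $\tau$. Since $L\to\infty$, we need to control derivatives of unbounded order.

## 3. Tori of revolution and slender necks

### 3.1. The equation in toroidal coordinates

We use the standard local theory in the following form.

**Proposition 3.1** ([7, 9, 10]). *For every smooth closed connected embedded surface in $B$, (MS) has a unique maximal smooth solution. On compact time intervals it depends continuously on the initial surface in $C^\infty$. It can be continued as long as it remains in a $C^\infty$ compact family of embedded surfaces in $B$.*

By uniqueness, the flow preserves rotation and reflection symmetries. Introduce coordinates $(x,y)\in\mathbb T\times[0,\infty)$ by $z+ir=2\tan\frac{x+iy}2$, so that

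$$
r=\Omega\sinh y,\qquad z=\Omega\sin x,\qquad \Omega=\frac2{\cosh y+\cos x}.
$$

They are conformal in the meridian plane, with factor $\Omega$. The axis is $\{y=0\}$, and $(z,r)=(x,y)$ to leading order at the origin. For a positive function $h$ on $\mathbb T$, the set $\Gamma=\{y=h(x)\}$ is an embedded torus. We orient it towards increasing $y$ and put

$$
u=\log h,\qquad D=h\,\partial_x .
$$

The area of $\Gamma$ is $2\pi\int r\Omega\sqrt{1+h'^2}\,dx$. Its first variation gives

$$
hH=-\alpha D^2u+\beta,\qquad
\alpha=\frac1{\Omega(1+h'^2)^{3/2}},\qquad
\beta=\frac{h\,(\partial_y-h'\partial_x)\log(r\Omega)}{\Omega\sqrt{1+h'^2}}, \tag{3.1}
$$

with coefficients evaluated at $y=h$. The flow (MS) says that $\mu|_\Gamma=H$ and that, for all axisymmetric $\phi\in H^1(B)$,

$$
\int_{\mathbb T}q\,\phi|_\Gamma\,dx=-\iint\nabla\mu\cdot\nabla\phi\;r\,dx\,dy,
\qquad q:=Jh^2u_t,\quad J:=\Omega^3\frac{\sinh h}{h}. \tag{3.2}
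$$

Here $\nabla=(\partial_x,\partial_y)$, and the double integral is over the meridian section of $B$. We denote the corresponding $L^2(r\,dx\,dy)$ norm by $\|\cdot\|_B$. The coefficients $\alpha,\beta,J$ are analytic functions of $(x,h,h')$ and equal $1$ at $(0,0,0)$. At each time, $h$ determines $\mu$, $q$ and $u_t$.

### 3.2. Necks and trace estimates

For small $\ell>0$ and a smooth function $f$ on $\mathbb T$, define

$$
w=\ell+\sqrt{\ell^2+d^2},\qquad Z=w\,\partial_x,\qquad f_m=\frac{w^m\partial_x^mf}{m!}.
$$

Then $w\simeq\ell+|x|$ and $|\partial_x^iw|\le C_iw^{1-i}$.

**Definition 3.2.** Fix $C_0\ge1$. A smooth even function $h>0$ is a *neck of scale $\ell$* if, with $\lambda=h(0)$,

$$
C_0^{-1}\max\{w^j,\ \lambda(w/\ell)^{5/4}\}\le h\le C_0w^{5/4},\qquad |u_m|\le C_0^m\quad(1\le m\le4), \tag{3.3}
$$

and $h\ge3/2$ for $|x|\ge\pi/2$.

Until Section 5.2, constants may depend on $C_0$, and $\ell$ is small in terms of $C_0$. We set

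$$
L=\log\frac\ell\lambda,\qquad \Lambda=\log\Big(2+\frac1w\Big),\qquad \Theta=\frac1\lambda\sqrt{\frac\ell L}.
$$

It follows from (3.3) that

$$
h/w\le Cw^{1/4},\qquad L\simeq|\log\ell|,\qquad \Lambda\ge cL(\ell/w)^{1/2}. \tag{3.4}
$$

The layer $\Sigma=\{h/2\le y\le3h/2\}$ lies in the ball of radius $7$. Fix a smooth axisymmetric cutoff $\chi$, depending only on $C_0$, that equals $1$ near the origin and on all such layers. We take it compactly supported in $B$ and zero for large $y$. On its support $r\simeq y$.

For a function $F$ on $\mathbb T$, let

$$
\|F\|_{\mathcal T}=\min\{\|\nabla\Phi\|_B:\ \Phi|_\Gamma=F\},
$$

with associated bilinear form $(\cdot,\cdot)_{\mathcal T}$. In particular $\|\nabla\mu\|_B=\|H\|_{\mathcal T}$. Let $\|F\|_s$ be the $H^s$ norm of $h^{1/2}F$ in the variable $\xi=\int dx/h$. Note that $\partial_\xi=D$ and $\|F\|_0=\|F\|$.

**Lemma 3.3.** *Let $h$ be a neck.*

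*(i) If $2h\le\sigma\le Cw$ and $|\sigma'|\le C$ on the support of $F$, then*

$$
\|F\|_{\mathcal T}^2\le C\int\frac{F^2+\sigma^2F'^2}{\log(\sigma/h)}\,dx .
$$

*(ii) For $F$ with values in a Hilbert space and operator valued $\mathsf M$,*

$$
c\|F\|_{\mathcal T}\le\|F\|_{1/2}\le C(\|F\|_{\mathcal T}+\|F\|),\qquad
\|\mathsf MF\|_{1/2}\le C\sup(|\mathsf M|+|D\mathsf M|)\,\|F\|_{1/2}.
$$

*Proof.* For (i), use the extension $\chi F\zeta$, where

$$
\zeta=\min\Big\{1,\frac{\log_+(\sigma/y)}{\log(\sigma/h)}\Big\}.
$$

Since $|h'/h|\le C/\sigma$,

$$
\int_0^\sigma\zeta_y^2\,y\,dy=\frac1{\log(\sigma/h)},\qquad
\int_0^\sigma(\zeta_x^2+\sigma^{-2}\zeta^2)\,y\,dy\le\frac C{\log^2(\sigma/h)}. \tag{3.5}
$$

Where $\zeta\nabla\chi\ne0$ we have $w\simeq1$, and hence $\log(\sigma/h)\simeq1$. This proves (i).

For (ii), the variables $(\xi,y/h)$ turn $\Sigma$ into a flat strip. Since $|h'|\le C$, the Dirichlet integral over $\Sigma$ is comparable to the flat one with weight $h$, and $|\partial_\xi\log h|\le C$. The first assertion follows from the extension and trace theorems on the strip. The second follows by interpolation between $s=0$ and $s=1$. ∎

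### 3.3. Generating series

Let $X$ be a formal variable and put $f^\sharp=\sum_{m\ge0}f_mX^m$. This is the Taylor series of $f(x+Xw(x))$, so $f\mapsto f^\sharp$ respects products and compositions. Moreover,

$$
(f')^\sharp=\frac{(f^\sharp)'}{1+Xw'},\qquad
Zf_m=(m+1)f_{m+1}+mw'f_m,\qquad
\partial_t(f_m)=(f_t)_m+m\frac{w_t}wf_m. \tag{3.6}
$$

Set

$$
v=u^\sharp-u,\qquad \tilde q=(1+Xw')\,q^\sharp .
$$

We call $\mathcal P(x;X,v,Dv)$ a *regular expression* if $\mathcal P$ is holomorphic in its last three arguments on a polydisc of fixed size about $0$, with $|\mathcal P|+|w\partial_x\mathcal P|\le C$ there. Here $\partial_x$ acts on the first argument. We write $\mathcal P_0=\mathcal P(x;0,0,0)$.

We have $h^\sharp=he^v$ and $(Df)^\sharp=e^v(1+Xw')^{-1}Df^\sharp$. Substituting these in (3.1) and (3.2) gives, for a neck,

$$
hH^\sharp=-\mathcal P\,D^2v+\mathcal S,\qquad Jh^2(u_t)^\sharp=\mathcal R\,\tilde q, \tag{3.7}
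$$

where $\mathcal P,\mathcal S,\mathcal R$ are regular expressions with $\mathcal P_0=\alpha$, $\mathcal S_0=hH$ and $\mathcal R_0=1$.

## 4. Linear theory

In this section the time is fixed and $h$ is a neck of scale $\ell$.

**Lemma 4.1 (Commutation).** *There are a series $\mu^\sharp=\sum\mu_mX^m$ with $\mu_0=\mu$ and a matrix series $\mathcal A$ with constant term $I$ that have the following properties. At each point, $\mathcal A$ is a holomorphic function of $(X,v,Dv)$, uniformly bounded on a fixed polydisc. Outside $\Sigma$ it depends only on $X$. With $G=(\mathcal A-I)\nabla\mu^\sharp$, we have for all $m\ge0$ and all Lipschitz $\phi$ on $\mathbb T$*

$$
\|\nabla\mu_m\|_B\le\|H_m\|_{\mathcal T}+\|G_m\|_B,\qquad
\Big|\int\tilde q_m\phi\,dx+(H_m,\phi)_{\mathcal T}\Big|\le\|G_m\|_B\|\phi\|_{\mathcal T}. \tag{4.1}
$$

*Proof.* Take $\chi_1\in C_c^\infty(\frac12,\frac32)$ with $\chi_1(1)=1$. For small real $X$, the map

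$$
\Psi_X(x,y)=\Big(x+X\chi w,\ \ y+\chi_1(y/h)\,\big[h(x+Xw)-h(x)\big]\Big)
$$

is a diffeomorphism of $B$ that preserves $\Gamma$ and each of its sides. Use the test function $\phi\circ\Psi_X^{-1}$ in (3.2) and change variables. This gives

$$
\int(1+Xw')\,q(x+Xw)\,\phi|_\Gamma\,dx=-\iint\mathcal A\,\nabla(\mu\circ\Psi_X)\cdot\nabla\phi\;r\,dx\,dy,
$$

where

$$
\mathcal A=\frac{r\circ\Psi_X}{r}\,\det(\nabla\Psi_X)\,(\nabla\Psi_X)^{-1}(\nabla\Psi_X)^{-T}.
$$

The bracket in $\Psi_X$ has Taylor series $h(e^v-1)$, which gives the stated form of $\mathcal A$.

The potential $\mu$ is continuous, and it is smooth up to $\Gamma$ from each side. Hence the Taylor coefficients $\mu_m$ of $\mu\circ\Psi_X$ are Lipschitz, have trace $H_m$, and satisfy

$$
\int\tilde q_m\,\phi|_\Gamma\,dx=-\iint(\nabla\mu_m+G_m)\cdot\nabla\phi\;r\,dx\,dy .
$$

For the first inequality in (4.1), test with the difference between $\mu_m$ and the minimizing extension of $H_m$. For the second, test with the minimizing extension of $\phi$. ∎

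For $0<\rho<1$ put $\gamma_m=\rho^{-m}(1+m)^{-4}$. This sequence satisfies $\sum_{i\le m}\gamma_i\gamma_{m-i}\le C\gamma_m$. Thus $\max_{m\le N}|f_m|/\gamma_m$ is an algebra norm on series truncated at order $N$, up to an absolute constant. From now on $C$ is independent of $\rho$, whereas $C_\rho$ may depend on it.

**Proposition 4.2 (Estimates of the flux).** *Suppose that*

$$
|Z^iu_m|\le C_1\rho\,w^{-i/10}\gamma_m\qquad(0\le i\le3,\ 1\le m\le N), \tag{4.2}
$$

*with $\rho$ small in terms of $C_0$ and $C_1$. Then $\|\nabla\mu\|_B\le C\Theta$, and*

$$
|D^iu_m|\le C\rho\gamma_m,\qquad \|\nabla\mu_m\|_B\le C\rho\gamma_m\Theta\qquad(0\le i\le3,\ 1\le m\le N). \tag{4.3}
$$

*Moreover, for $0\le m\le N-2$,*

$$
|q_m|+h^2|(u_t)_m|\le\frac{C_\rho}{L\lambda}\Big(\frac\ell w\Big)^{1/4}(1+m)^s\gamma_m. \tag{4.4}
$$

*This holds with $s=2$ everywhere, and with $s=\frac12$ wherever $m\le w^{-1/10}$. The constants may depend on $C_1$ but not on $N$.*

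*Proof. Step 1. Energy bounds.* The first bound in (4.3) follows from $D=(h/w)Z$ and (3.4). In the same way, $|ZD^iu_m|\le C\rho w^{-1/10}\gamma_m$ for $i\le2$. By (3.7) and the algebra property,

$$
|H_m|+w^{1/10}|ZH_m|\le C\rho\gamma_m/h\qquad(1\le m\le N).
$$

The same bound holds for $m=0$ without the factor $\rho$. Apply Lemma 3.3(i) with $\sigma=2h+\sqrt{hw}$. By (3.3) and (3.4),

$$
\int\Big(\frac1{h^2\Lambda}+\frac{w^{-1/5}}{hw}\Big)dx\le\frac{C\ell}{L\lambda^2}+\frac{C\ell^{-1/5}}\lambda\le C\Theta^2 .
$$

Hence $\|H\|_{\mathcal T}\le C\Theta$ and $\|H_m\|_{\mathcal T}\le C\rho\gamma_m\Theta$.

Let $S=\max_{1\le m\le N}\|\nabla\mu_m\|_B/\gamma_m$. The coefficients of $\mathcal A-I$ are bounded by $C\rho\gamma_m$, so $\|G_m\|_B\le C\rho\gamma_m(\Theta+S)$. Now (4.1) gives $S\le C\rho(\Theta+S)$, which proves (4.3). It also gives

$$
\Big|\int\tilde q_m\phi\,dx\Big|\le C\gamma_m\Theta\|\phi\|_{\mathcal T}\qquad(0\le m\le N).
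$$

*Step 2. Pointwise bounds.* Fix $x_0$, and evaluate $w,h,\Lambda$ there. Let $cw^{11/10}\le a\le c'w$, with $c'$ so small that $w$ and $h$ vary by at most a factor $2$ on $\{|x-x_0|\le a\}$. Call $\phi$ a bump if it is supported in this interval and $|\phi|+a|\phi'|\le1$.

We have $a/h\ge cw^{-3/20}$. Thus Lemma 3.3(i) with $\sigma=2h+a$ gives $\|\phi\|_{\mathcal T}^2\le Ca/\Lambda$ for every bump. Also, $q_m=\sum_i(-w')^i\tilde q_{m-i}$, and $(w')^i\phi$ is $C^i$ times a bump. For small $\rho$ we conclude that

$$
\Big|\frac1a\int q_m\phi\,dx\Big|\le C\gamma_m\Theta(a\Lambda)^{-1/2}.
$$

Differentiating a cutoff of $\frac12|x-x_0|$ twice gives an identity

$$
f(x_0)=\frac1a\int(f\phi_1+a^2f''\phi_2)\,dx,
$$

where $\phi_1,\phi_2$ are bounded multiples of bumps. By (3.6), $w^2q_m''$ is a combination of $q_m,q_{m+1},q_{m+2}$. Its coefficients and their $Z$-derivatives are $O((1+m)^2)$. Therefore

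$$
|q_m(x_0)|\le C_\rho\gamma_m\Theta\,(1+ma/w)^2(a\Lambda)^{-1/2}.
$$

Take $a=c'w$ in general, and $a=c'w/(1+m)$ when $m\le w^{-1/10}$. By (3.4), $\Theta(w\Lambda)^{-1/2}\le C(L\lambda)^{-1}(\ell/w)^{1/4}$. This proves (4.4) for $q_m$. The bound for $(u_t)_m$ follows from (3.7) by convolution. ∎

We can now justify (2.1).

**Proposition 4.3 (The reduced equation).** *Fix $A\geq 1$ and $n\in\mathbb N$. There is a nondecreasing function $\varepsilon(\ell)$, tending to $0$ as $\ell\to0$, with the following property. If $h$ is a neck of scale $\ell$ and $|u_m|\le A^m$ for all $m\ge1$, then*

$$
\Big|w^m\partial_x^m\Big(\partial_t(h^3)+\frac3L\Big)\Big|\le\varepsilon(\ell)\,\frac h{L\lambda}\qquad(0\le m\le n). \tag{4.5}
$$

*Proof.* Write $\partial_t(h^3)+3/L=\frac{3h}{L\lambda}f$, where $f=L\lambda h^2u_t+\lambda/h$. Condition (4.2) holds with $C_1=C_1(A)$ for all $N$ and all small $\rho$. Proposition 4.2 then gives $|f_m|\le C_m(\ell/w)^{1/4}$ for every $m$. By the Arzelà–Ascoli theorem, it suffices to show that $f(\ell\,\cdot)\to0$ in distributions along any sequence of such necks with $\ell\to0$.

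Let $\varphi\in C_c^\infty(-a,a)$. Constants may now depend on $\varphi$ and $a$. On $|x|\le a\ell$ we have $h\simeq\lambda$, $hH\to1$ and $J\to1$.

On the part $|x|\ge\pi/2$ of $\Gamma$, which is uniformly regular, $|\mu|\le C$. Since $\Theta\ge1$, the Sobolev and trace inequalities give $\|\mu\|_{L^6(B)}\le C\Theta$. The region $\{|x|\le a\ell,\ \ell\le y\le2\ell\}$ has volume comparable to $\ell^3$. Hence there is a constant $\sigma\in[\ell,2\ell]$ with

$$
\int_{|x|\le a\ell}|\mu(x,\sigma)|\,dx\le C\Theta\sqrt\ell=\frac{C\ell}{\lambda\sqrt L}.
$$

Test (3.2) with $\varphi(x/\ell)\zeta$, where $\zeta$ is the function in Lemma 3.3. On its support $r=y(1+O(\ell^2))$. By (3.5), the $x$-derivatives contribute $O(\Theta\sqrt\ell/L)$. Integrating the remaining term in $y$, we obtain

$$
\int q\,\varphi(x/\ell)\,dx=\int\frac{\mu(x,\sigma)-H}{\log(\sigma/h)}\,\varphi(x/\ell)\,dx+O\Big(\frac\ell{\lambda L^{3/2}}\Big).
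$$

Since $\log(\sigma/h)=L+O(1)$, multiplication by $L\lambda/\ell$ shows that $\int f(\ell\eta)\varphi(\eta)\,d\eta\to0$. ∎

## 5. Nonlinear analysis

### 5.1. Propagation of analyticity

The next result reduces the control of all derivatives to the control of finitely many.

**Proposition 5.1.** *Given $C_0$, there exist $\rho,\ell_*>0$ and an integer $m_0>2j$ with the following property. Let $h$ be a smooth solution on $[0,t_1]$ that is a neck of scale $\ell(t)\le\ell_*$ at each time, where $\ell\in C^1$ and*

$$
-\dot\ell\ge\frac{\ell}{C_0L\lambda^3}. \tag{5.1}
$$

*Suppose that $|u_m|\le C_0^m$ for $1\le m\le m_0$ on $[0,t_1]$, and for all $m\ge1$ at $t=0$. Then $|u_m|\le\rho^{-m}$ for all $m\ge1$ on $[0,t_1]$.*

*Proof.* By (5.1) and (3.3),

$$
-\frac{w_t}w\ge\frac c{L\lambda^2h}. \tag{5.2}
$$

We choose $\rho$ small, then $m_0$ large, then $\ell_*$ small. Finally we take an integer $M$, large in terms of these and of $\ell(t_1)$. The constants $C$ and $C_\rho$ below do not depend on $m_0$ or $M$.

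Truncate all series at order $M$. Put $k=10j+9$ and $\omega_m=(1+m)^k\rho^m$, and for a series $f$ define

$$
|f|^2=\sum_{m\le M}\omega_m^2|f_m|^2,\qquad |f|_*=\sum_{m\le M/2}\rho^m|f_m|.
$$

The first is a Hilbert norm, with inner product $\langle\cdot,\cdot\rangle$. We use it to define all norms of series valued functions. With a large constant $K=K(C_0)$, set

$$
\mathcal E=\int\big(K|v|^2+\alpha J|Dv|^2\big)h\,dx,\qquad
\mathcal D=\sum_{m=1}^Mm\,\omega_m^2\|U_m\|^2,\qquad U_m=(u_m,Du_m).
$$

We make the bootstrap assumptions

$$
\mathcal E\le1,\qquad |u_m|\le\rho^5\gamma_m\quad(m_0<m<M). \tag{5.3}
$$

At $t=0$ we have $\mathcal E\le C\rho^2\le\frac14$, and the second bound holds with a factor $\frac12$. By continuity, it suffices to improve both bounds by a factor $\frac12$.

*Step 1. Consequences of (5.3).* Apply the Sobolev inequality on an interval of length $cw$, and use (3.6) and $h\ge cw^j$. For $m<M$ this gives

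$$
|u_m|\le C_\rho\,m\,\omega_m^{-1}(hw)^{-1/2}\le C_\rho\,m^{5-k}w^{-j}\gamma_m .
$$

If $m\ge w^{-1/10}$, then $w^{-j}\le m^{10j}$. For large $m_0$ we deduce

$$
|u_m|\le\tfrac12\rho^5m^{-3}\gamma_m\qquad\text{if } m_0<m<M\text{ and }m\ge w^{-1/10}. \tag{5.4}
$$

By (3.6), $|Z^iu_m|\le C\sum_{n=m}^{m+i}n^i|u_n|$ for $i\le3$. Bound each term by the hypothesis if $n\le m_0$, by (5.3) if $m_0<n\le w^{-1/10}$, and by (5.4) otherwise. This proves (4.2) with $N=M-4$ and a constant $C_1$ depending only on $C_0$. Hence (4.3) and (4.4) are available.

*Step 2. Improvement of the pointwise bound.* Fix $x$ and $m_0<m<M$. Since $w$ decreases in time, the times at which $m\le w^{-1/10}$ form a terminal interval, possibly empty. Before this interval, (5.4) applies. At its left endpoint, $|u_m|\le\frac12\rho^5\gamma_m$ by (5.4) or by the initial bound.

On the interval $m\le M-6$, because $M$ is large. Thus (3.6), (4.4) and (5.2) give

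$$
\partial_t|u_m|\le\frac{|w_t|}w\big(-m|u_m|+C_\rho\sqrt m\,\gamma_m\big).
$$

If $C_\rho m_0^{-1/2}<\frac12\rho^5$, the bound $|u_m|\le\frac12\rho^5\gamma_m$ persists.

*Step 3. The principal terms.* Split each product of series according to which index is smaller:

$$
fg=T_fg+T'_gf,\qquad T_fg=\sum_{i\le n}f_ig_nX^{i+n}.
$$

The operators $T_f$ and $T'_f$ have norm at most $2^k|f|_*$. By (4.3), $|D^iv|_*\le C\rho$ for $i\le3$. Put $\nu=|v|+|Dv|$. Summing power series, we find for every regular expression $g$ that

$$
|g-g_0|_*+|D(g-g_0)|_*\le C\rho,\qquad |g|\le C(1+\nu),\qquad |Dg|\le C(1+\nu+|D^2v|).
$$

We call any series that satisfies the last two bounds a *remainder*. Define

$$
F=-\alpha h^{-1}D^2v,\qquad Y=\lambda^{-1}(1+\|\nu\|).
$$

Since $\|F\|_{-1}\le CY$, interpolation and Lemma 3.3(ii) give

$$
\|F\|_{1/2}\le C(\|F\|_{\mathcal T}+Y). \tag{5.5}
$$

For a remainder $g$, interpolation also gives $\|g/h\|_{1/2}^2\le CY(Y+\|F\|)$.

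We write $f\approx F$ if $\|f-F\|_{1/2}\le C\rho\|F\|_{\mathcal T}+C_\rho Y$. This relation is preserved when we add $g/h$ with $g$ a remainder. It is also preserved when we multiply by $I+\mathsf M$ with $|\mathsf M|+|D\mathsf M|\le C\rho$.

By (3.7),

$$
h(H^\sharp-H)=-\alpha D^2v-T_{\mathcal P-\alpha}D^2v+\big[\mathcal S-hH-T'_{D^2v}(\mathcal P-\alpha)\big],
$$

and the bracket is a remainder. Next, $|\tilde q|_*\le C_\rho/\lambda$ by (4.4). Splitting the second identity in (3.7) in the same way, we obtain

$$
H^\sharp-H\approx F,\qquad
Jh^2\big((u_t)^\sharp-u_t\big)=(I+T_{\mathcal R-1})(\tilde q-q)+e,\qquad\|e\|\le C_\rho Y. \tag{5.6}
$$

*Step 4. The commutator.* By Lemma 4.1, $|\mathcal A-I|_*\le C\rho$ and $|\mathcal A-I|\le C(1+\mathbf 1_\Sigma\,\nu)$. The maximum principle gives $|\mu|\le C/\lambda$. Schauder estimates at the scale $h$, which apply by (3.3), then give $|\nabla\mu|\le C/(\lambda h)$ in $\Sigma$. Consequently $\|(\mathcal A-I)\nabla\mu\|_B\le CY$.

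By (4.3), the function $|\nabla(\mu^\sharp-\mu)|_*$ has $\|\cdot\|_B$ norm at most $C\rho\Theta$. Therefore

$$
\|G\|_B\le CY+C\rho\|\nabla(\mu^\sharp-\mu)\|_B+C\rho\Theta\sup\nu .
$$

By (4.1), (5.6) and absorption,

$$
\|G\|_B\le C\rho\|F\|_{\mathcal T}+C_\rho Y+C\rho\Theta\sup\nu. \tag{5.7}
$$

To estimate the supremum, use $\sup|U_m|^2\le C\|U_m\|(\|U_m\|+\|U_m'\|)$. From (3.6) and $[Z,D]=(Zu-w')D$ we get

$$
|ZU_m|\le Cm(|U_m|+|U_{m+1}|).
$$

We use this for $m<M$, together with $w\ge\ell$ and $\omega_m\le\omega_{m+1}/\rho$. For $m=M$ we use $\omega_M\|U_M'\|\le C(\|F\|+Y)$. The result is

$$
\sup\nu^2\le\frac C{\rho\ell}\,\mathcal D+CM^{-1/2}\mathcal D^{1/2}(\|F\|+Y). \tag{5.8}
$$

*Step 5. The energy estimate.* By (3.6), $\dot{\mathcal E}$ is a sum of three terms $I_1,I_2,I_3$.

In $I_1$ the time derivative falls on the weights $h$ and $\alpha Jh^3$. By (4.4), $|u_t|+|Du_t|\le C_\rho/(\lambda h^2)$. Hence $I_1\le C_\rho Y^2$.

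The term $I_2$ comes from $m(w_t/w)u_m$:

$$
I_2=2\sum_{m=1}^Mm\,\omega_m^2\int\Big[\frac{w_t}w\big(Ku_m^2+\alpha J(Du_m)^2\big)+\alpha J\,D\Big(\frac{w_t}w\Big)u_mDu_m\Big]h\,dx .
$$

Since $|D(w_t/w)|\le C|w_t/w|$, the mixed term is absorbed when $K$ is large. By (5.2), $I_2\le-c\,\mathcal D/(L\lambda^2)$.

The last term is, after an integration by parts,

$$
I_3=2\int\big\langle Jh^2\big((u_t)^\sharp-u_t\big),\Phi\big\rangle\,dx,\qquad
\Phi=\frac{Khv-(\alpha Jh^2Dv)'}{Jh^2}.
$$

Here $h(\Phi-F)$ is a remainder, so $\tilde\Phi=(I+T_{\mathcal R-1})^*\Phi$ satisfies $\tilde\Phi\approx F$. For small $\rho$, (4.1) and (5.5)–(5.7) give

$$
\begin{aligned}
I_3&\le-2(H^\sharp-H,\tilde\Phi)_{\mathcal T}+2\|G\|_B\|\tilde\Phi\|_{\mathcal T}+C_\rho Y\|\Phi\|\\
&\le-\|F\|_{\mathcal T}^2+C\rho^2\Theta^2\sup\nu^2+C_\rho Y^2 .
\end{aligned}
$$

Now insert (5.8). Its first term contributes $C\rho\,\mathcal D/(L\lambda^2)$, which $I_2$ absorbs for small $\rho$. Its second term is absorbed by Young's inequality and (5.5) once $M$ is large. We arrive at

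$$
\dot{\mathcal E}\le-\frac c{L\lambda^2}\,\mathcal D+\frac{C_\rho}{\lambda^2}\Big(1+\sum_{m=1}^M\omega_m^2\|U_m\|^2\Big). \tag{5.9}
$$

The negative term absorbs all modes with $m\ge C'_\rho L$. The other modes are bounded by (4.3). Hence $\dot{\mathcal E}\le C_\rho L^{2k}\lambda^{-2}$. By (5.1) and $\lambda\le C\ell^{5/4}$,

$$
\mathcal E(t)\le\frac14+C_\rho\int_0^{\ell_*}|\log\ell|^{2k+1}\ell^{1/4}\,d\ell\le\frac12
$$

for small $\ell_*$. This closes (5.3). Since $M$ can be arbitrarily large, the proposition follows. ∎

### 5.2. Ansatz and modulation

Let $p=h^3$. For small $\ell_0>0$ and small $\mathbf c^0\in\mathbb R^{j-1}$, take the initial datum

$$
p(0,x)=\ell_0^{2j}+\sum_{i=1}^{j-1}c^0_i\,\ell_0^{2j-2i}d^{2i}+d^{2j}. \tag{5.10}
$$

The solution stays even, so $p=\sum_{i=0}^ja_i(t)\,d^{2i}+O(d^{2j+2})$ near $x=0$. Define

$$
\lambda^3=a_0,\qquad b=a_j,\qquad \ell^{2j}=\frac{\lambda^3}b,\qquad
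\tau=\log\frac{\ell_0}\ell,\qquad c_i=\frac{a_i\ell^{2i}}{\lambda^3}\quad(1\le i<j).
$$

At $t=0$ we have $b=1$, $\ell=\ell_0$ and $\mathbf c=(c_i)=\mathbf c^0$.

Suppose that (4.5) holds with $n\ge2j$, and write $\varepsilon=\varepsilon(\ell)$. Evaluating it at $x=0$ gives $\dot a_0=-(3+O(\varepsilon))/L$ and $|\dot a_i|\le C\varepsilon\ell^{-2i}/L$ for $1\le i\le j$. This yields the modulation equations

$$
2jL\lambda^3\dot\tau=3+O(\varepsilon),\qquad
\partial_\tau\log b=O(\varepsilon),\qquad
\partial_\tau c_i=\big(2j-2i+O(\varepsilon)\big)c_i+O(\varepsilon). \tag{5.11}
$$

The coefficient $b$ may drift slowly, and a point that has left the neck no longer follows this drift. To record this, let $t_x$ be the first time at which $\ell\le|x|$, or $\infty$ if there is none. Put $b_x(t)=b(\min\{t,t_x\})$. We treat $b_x$ as a constant when we differentiate in $x$.

### 5.3. Bootstrap argument

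We consider the bounds

$$
|2jL\lambda^3\dot\tau-3|\le1,\qquad |\partial_\tau\log b|\le\delta_1, \tag{5.12}
$$

$$
\big|w^m\partial_x^m(p-\lambda^3-b_xd^{2j})\big|\le\delta_1(\lambda^3+b_xd^{2j})\qquad(0\le m\le m_0), \tag{5.13}
$$

$$
|\mathbf c|\le\delta_2 . \tag{5.14}
$$

**Proposition 5.2 (Bootstrap).** *There are constants $m_0,\delta_1,\delta_2,\ell_0$ and a vector $\mathbf c^0$ such that the solution with datum (5.10) satisfies (5.12)–(5.14) throughout its maximal interval of existence.*

We first fix $C_0=C_0(j)$ and take $\rho,m_0$ from Proposition 5.1. We then choose $\delta_1$, $\delta_2$ and $\ell_0$ small, in this order. In what follows, $C$ depends only on $j$, and $C'$ may also depend on $m_0$. The function $\varepsilon$ is that of Proposition 4.3 with $A=\rho^{-1}$ and $n=m_0$.

### 5.4. A priori estimates

**Lemma 5.3.** *If (5.12)–(5.14) hold on $[0,t_1]$, then $|u_m|\le\rho^{-m}$ for all $m\ge1$, and (4.5) and (5.11) hold there. Moreover, the inequalities (5.12) and (5.13) hold with their right-hand sides halved.*

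*Proof. Step 1. The hypotheses of Proposition 5.1.* Take $\delta_1\le\frac14$. By (5.12), $\lambda^3=b\ell^{2j}$ decreases exponentially in $\tau$, and

$$
cw^{1/4}\le b_x\le Cw^{-1/4},\qquad b_x/b\ge c(\ell/w)^{1/4},\qquad \lambda^3+b_xd^{2j}\simeq b_xw^{2j}.
$$

Together with (5.13) and $j\ge2$, this gives the bounds on $h$ in (3.3). For $|x|\ge\pi/2$ we have $b_x=1$ and $d^{2j}\ge4$, so $h\ge3/2$ when $\delta_1$ is small.

For fixed $x$, the function $\lambda^3+b_xd(\cdot)^{2j}$ differs from its value at $x$ by at most half that value on a complex disc of radius $cw(x)$. Apply Cauchy's estimates to its logarithm. If $\delta_1$ is small in terms of $m_0$, then (5.13) gives $|u_m|\le C_0^m$ for $1\le m\le m_0$, with $C_0$ depending only on $j$. At $t=0$ the same argument applies directly to (5.10), for all $m$.

Finally, (5.12) implies (5.1). Propositions 5.1 and 4.3 now give the first assertion, and (5.11) improves (5.12) when $\ell_0$ is small.

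*Step 2. The inner region.* Let $|x|\le\ell$ and $2j<m\le m_0$. At the present time and all earlier times, (4.5) gives

$$
|\partial_\tau\partial_x^mp|\le C'\varepsilon(\ell)\,b\,\ell^{2j-m}. \tag{5.15}
$$

The quantity $b\ell^{2j-m}$ is at least $\ell_0^{-1}$ initially, and its logarithm grows at a rate at least $\frac12$ in $\tau$. Also $|\partial_x^mp(0,\cdot)|\le C'$. Integration gives

$$
\ell^m|\partial_x^mp|\le C'(\ell_0+\varepsilon(\ell_0))\lambda^3 .
$$

The same bound holds for $p-\sum_{i\le j}a_id^{2i}$, because $|a_i|\le b$. This difference vanishes to order $2j+2$ at $x=0$. Taylor's formula and (5.14) therefore give (5.13) on $|x|\le\ell$, with $\delta_1$ replaced by

$$
\delta_3=C'\big(\delta_2+\ell_0+\varepsilon(\ell_0)\big).
$$

*Step 3. The outer region.* Let $|x|>\ell(t)$. At time $t_x$, the bound (5.13) holds with constant $\delta_3$, by Step 2 or by (5.10). On $[t_x,t]$ we have $w\simeq|x|$ and $h^3\simeq b_x|x|^{2j}$. By (4.5), applied at $x$ and at $0$,

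$$
\big|w^m\partial_\tau\partial_x^m(p-\lambda^3-b_xd^{2j})\big|\le C'\varepsilon(\ell_0)\lambda^2h .
$$

The $\tau$-integral of $\lambda^2$ over this interval is at most $C\lambda(t_x)^2\le C(b_x|x|^{2j})^{2/3}$. Hence (5.13) holds with constant $C'\delta_3$, which is less than $\delta_1/2$ by our choice of parameters. ∎

### 5.5. Control of the unstable part

*Proof of Proposition 5.2.* Let $|\mathbf c^0|\le\delta_2$. At $t=0$, (5.13) holds strictly by (5.10). So does (5.12), by Proposition 4.3 applied to the initial datum. By Lemma 5.3 and continuity, both persist as long as (5.14) holds. During this time, (5.11) gives

$$
\partial_\tau|\mathbf c|^2\ge2|\mathbf c|^2-C\varepsilon(\ell)|\mathbf c|. \tag{5.16}
$$

The right-hand side is positive when $|\mathbf c|=\delta_2$.

Suppose that for every $\mathbf c^0$ the vector $\mathbf c$ reaches the sphere $|\mathbf c|=\delta_2$ before the maximal time. By (5.16) the crossing is transversal. By Proposition 3.1, the first hitting point then depends continuously on $\mathbf c^0$. It equals $\mathbf c^0$ when $|\mathbf c^0|=\delta_2$. This gives a retraction of a closed ball onto its boundary, which contradicts Brouwer's theorem. ∎

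### 5.6. Existence of finite time pinch-off

*Proof of Theorem 1.1.* Take the solution of Proposition 5.2, with maximal time $T$. Its initial surface is a real analytic embedded torus in $B$.

*Finite time and rate.* By Lemma 5.3, $\frac d{dt}\lambda^3\le-c/|\log\lambda|$, so $T<\infty$. If $\lambda$ had a positive limit, so would $\ell$. The bounds on all $u_m$ would then allow us to continue the solution by Proposition 3.1. Hence $\lambda\to0$, $\ell\to0$ and $\tau\to\infty$.

By (5.11), $\log b=o(\tau)$. Therefore $\ell^{2j}=\lambda^{3+o(1)}$, and

$$
L=\Big(\frac{2j-3}{6j}+o(1)\Big)|\log\lambda^3|,\qquad
\frac d{dt}\lambda^3=-\Big(\frac{18j}{2j-3}+o(1)\Big)\frac1{|\log\lambda^3|}.
$$

Integrating up to $T$ gives (1.2) with $\lambda$ in place of $R_{\min}$, as well as the stated size of $\ell$.

*Profile.* The quantity $\varepsilon(\ell(t))$ does not increase. If $|\mathbf c|$ exceeded $C\varepsilon(\ell)$ at some time, (5.16) would force it to grow exponentially, contrary to (5.14). Hence $\mathbf c\to0$.

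The estimate (5.15) holds on $|x|\le a\ell$ for every fixed $a$, with a constant depending on $a$. Since $\varepsilon(\ell)\to0$, integrating it gives $\ell^{2j+1}\lambda^{-3}\partial_x^{2j+1}p\to0$ uniformly there. By Taylor's formula,

$$
\lambda^{-3}p(t,\ell\eta)\to1+\eta^{2j}
$$

locally uniformly. The bounds on $u_m$ upgrade this to convergence in $C^\infty_{\rm loc}$. Together with (3.3), it also shows that $\min h=(1+o(1))\lambda$.

Near the origin, $r/y$ and $z/x$ are analytic and equal to $1+O(x^2+y^2)$. Thus $\Gamma_t$ is a graph $r=R(t,z)$ there, and $R_{\min}=(1+o(1))\lambda$. This proves (1.2) and (1.3). By (3.1), $\lambda H(t,0)\to1$.

*The limit surface.* Apply Proposition 4.3 with arbitrary $n$. On compact subsets of $\mathbb T\setminus\{0\}$, every spatial derivative of $p_t$ is $O(1/\lambda)$, which is integrable in time by (1.2). So $p$ converges smoothly on these sets. By (5.13), $p(T,x)\simeq b(t_x)|x|^{2j}>0$ for $x\ne0$. Since $b(t_x)=|x|^{o(1)}$ as $x\to0$, we obtain $R(T,z)=|z|^{2j/3+o(1)}$. ∎
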